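\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bT}{\mathbb{T}}
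\newcommand{\fc}{\mathfrak{c}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\underline{STEP #1:}}}
\newcommand{\case}[1]{\medskip\noindent\textbf{\underline{Case #1:}}}

\begin{document}

\title[The Error Term in the Fourth Power Mean]{The Error Term in the Fourth Power Mean of Dirichlet $L$-functions in $\mathbb{F}_q[T]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fourth moment of Dirichlet $L$-functions over the primitive characters of a modulus $R\in\Fq[T]$, with $q$ fixed and $\deg R\to\infty$. Its leading term was found by Andrade and Yiasemides. We obtain the full conjectured main term with an error $O(\fc^{\deg R}|R|^{3/4})$, where $\fc$ is an absolute constant. The error is therefore $O(|R|^{3/4+\epsilon})$ once $q$ is large in terms of $\epsilon$. The result holds for every modulus, in every characteristic, and uniformly in four shifts along the critical line.
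\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent The Dirichlet $L$-functions of a single modulus are a basic test case for the moment conjectures. Over the integers, Heath-Brown \cite{HB} found the leading term of their fourth moment for moduli $m$ with few prime factors, and Soundararajan \cite{So} removed this restriction. Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predict an explicit quartic polynomial $\cQ_m$ such that
\[
\frac{1}{\phi^*(m)}\sumstar_{\chi \bmod m}\Big|L\Big(\frac12,\chi\Big)\Big|^4=\cQ_m(\log m)+O(m^{-\vartheta+\epsilon})
\]
with $\vartheta=\frac12$. For prime $m$, Young \cite{Yo} proved this with $\vartheta=\frac{5}{512}$, and Blomer, Fouvry, Kowalski, Michel and Mili\'cevi\'c \cite{BFKMM} with $\vartheta=\frac1{20}$. Wu \cite{Wu} treated general moduli, and his saving becomes $\vartheta=\frac1{14}$ under the Ramanujan--Petersson conjecture.

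Over $\Fq[T]$, Tamam \cite{Ta} found the leading term for prime moduli. For a general modulus $R$, Andrade and Yiasemides \cite{AY} showed that
\[
\sumstar_{\chi \bmod R}\Big|L\Big(\frac12,\chi\Big)\Big|^4
=\frac{1-q^{-1}}{12}\phi^*(R)\prod_{P\mid R}\frac{(1-|P|^{-1})^3}{1+|P|^{-1}}(\deg R)^4\Bigg(1+O\bigg(\sqrt{\frac{\omega(R)}{\deg R}}\bigg)\Bigg).
\]

We prove the full asymptotic formula for every $R$, with the saving
\[
\vartheta=\frac14-O\Big(\frac1{\log q}\Big).
\]
Two limitations should be noted. The saving is positive only when $q$ exceeds an absolute constant, and we do not reach $\vartheta=\frac12$. For comparison, Sawin \cite{Sa3} has shown that in characteristic $2$ the shifted and twisted fourth moment admits no uniform saving beyond $\frac13$.

The closest earlier results for large fixed $q$ are also due to Sawin. He estimated divisor sums in short intervals \cite{Sa1} and in progressions to square-free moduli \cite{Sa2}, and deduced asymptotics for the moments of $L(\frac12,\chi)^k$, without absolute values. In both papers he identifies the lack of a suitable compactification as the obstacle to general moduli. The shifted convolution problem for the divisor function, for all $q$, is treated by Florea, Lal\'in, Malik and Sahay \cite{FLMS}.

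The fourth moment leads to the congruence $AB\equiv CD \bmod R$, which we detect with additive characters. The resulting sum over fractions $\alpha/R$ is homogeneous in $\alpha$, so projective space serves as a compactification for every $R$. We estimate the sum by deforming it to a generic one and bounding the support of the vanishing cycles. This method goes back to Katz's appendix to \cite{Ho}, and we use it much as Sawin does in \cite{Sa1,Sa2}. Here it meets two singular loci that are too large to be ignored. The first comes from the diagonal $AB=CD$, and we choose deformations that preserve it. The second comes from the repeated factors of $R$. It does carry vanishing cycles, but they inherit a unipotent symmetry, which allows us to deform them a second time. The remaining exceptional set has dimension about $\frac12\deg R$, and this gives the exponent $\frac34$. The main terms are recovered from the singular series by a calculation of the kind found in \cite{Yo,CK}.

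\section{Statement of Results}

\noindent Let $q$ be a power of a prime $p$, and let $\cA=\Fq[T]$. We write $\cM$ for the set of monic polynomials, $\cM_m$ for those of degree $m$, and $|A|=q^{\deg A}$. The letter $P$ denotes a monic prime. Throughout, $R\in\cM$ has degree $n\geq2$. A star on a sum restricts it to primitive characters, of which there are $\phi^*(R)$. A character is \emph{even} (sign $+$) if it is trivial on $\Fq^*$, and \emph{odd} (sign $-$) otherwise. We put
\[
\cL(\xi,\chi):=\sum_{A\in\cM}\frac{\chi(A)}{|A|^{1/2}}\xi^{\deg A},
\]
so that $L(\frac12+it,\chi)=\cL(q^{-it},\chi)$. The following is the main term given by the recipe of \cite{CFKRS}.

\begin{definition}[The Main Term]
Let
\begin{gather*}
\zeta_R(u):=\frac1{1-u}\prod_{P\mid R}\Big(1-\frac{u^{\deg P}}{|P|}\Big),\\
\cX_-(u):=u^{n-1},\qquad \cX_+(u):=u^{n-1}\frac{\sqrt q-u}{\sqrt q\,u-1}.
\end{gather*}
For $\xi=(\xi_1,\xi_2,\xi_3,\xi_4)$ put $(z_1,z_2,z_3,z_4)=(\xi_1,\xi_2,\xi_3^{-1},\xi_4^{-1})$ and
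\begin{equation}\label{mainterm}
\cQ_R^\pm(\xi):=\sum\frac{\cX_\pm(z_k)\cX_\pm(z_l)}{\cX_\pm(z_3)\cX_\pm(z_4)}\,
\frac{\zeta_R(\frac{z_i}{z_k})\zeta_R(\frac{z_i}{z_l})\zeta_R(\frac{z_j}{z_k})\zeta_R(\frac{z_j}{z_l})}{\zeta_R(\frac{z_iz_j}{qz_kz_l})}.
\end{equation}
The sum is over the six pairs $\{i,j\}\subset\{1,2,3,4\}$, and $\{k,l\}$ is the complementary pair. Finally,
\[
\cQ_R:=\frac{1}{q-1}\cQ_R^++\frac{q-2}{q-1}\cQ_R^-.
\]
\end{definition}

\noindent We call the terms $\{i,j\}=\{1,2\}$ and $\{3,4\}$ the \emph{zero-swap} and \emph{two-swap} terms, and the other four the \emph{one-swap} terms. The function $\cX_\pm(z_3)\cX_\pm(z_4)\cQ_R^\pm$ is symmetric in the $z_i$, so its simple poles along $z_i=z_k$ cancel. Hence $\cQ_R^\pm$ is holomorphic for $q^{-1/3}<|\xi_i|<q^{1/3}$.

\begin{theorem}\label{main}
There is an absolute constant $\fc$ such that, for all $q$, all $R$, and all $\xi$ with $|\xi_1|=\dots=|\xi_4|=1$,
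\[
\sumstar_{\chi\bmod R}\cL(\xi_1,\chi)\cL(\xi_2,\chi)\cL(\xi_3,\overline\chi)\cL(\xi_4,\overline\chi)=\phi^*(R)\cQ_R(\xi)+O_q\big(\fc^{\deg R}|R|^{3/4}\big).
\]
\end{theorem}

\begin{corollary}
Let $\epsilon>0$ and $q\geq\fc^{1/\epsilon}$. Then, for all $R$,
\[
\sumstar_{\chi \bmod R}\Big|L\Big(\frac12,\chi\Big)\Big|^4=\phi^*(R)\cQ_R(1,1,1,1)+O_q\big(|R|^{3/4+\epsilon}\big).
\]
\end{corollary}

\noindent As in \cite{CFKRS}, $\cQ_R(1,1,1,1)$ is a quartic polynomial in $\deg R$ whose coefficients depend on $q$ and on the primes dividing $R$. Its leading term is the one found in \cite{AY}.

We write $U\lesssim V$ if $|U|\leq c(q)\fc^nV$ for some absolute constant $\fc$. This absorbs powers of $n$, and divisor functions of polynomials of degree $O(n)$.

\section{Function Field Background}

\noindent We begin with two facts about primitive characters; see \cite[Section 3]{AY}. For $(XY,R)=1$,
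\begin{equation}\label{orth}
\Pi(X,Y):=\sumstar_{\chi\bmod R}\chi(X)\overline\chi(Y)=\sum_{F\mid (R,X-Y)}\mu(R/F)\phi(F),
\end{equation}
and $\Pi(X,Y)=0$ otherwise. If $\chi$ is primitive of sign $\pm$, then
\begin{equation}\label{fe}
\cL(\xi,\chi)=W(\chi)\cX_\pm(\xi)\cL(\xi^{-1},\overline\chi),\qquad W(\chi)W(\overline\chi)=1.
\end{equation}

For a Laurent series $\theta$ in $1/T$, let $\Res\theta$ be the coefficient of $T^{-1}$. Fix a non-trivial character $\psi$ of $\Fq$ and put $e(\theta)=\psi(\Res\theta)$. We give $\bT=\{|\theta|<1\}$ measure $1$. For $\theta\in\bT$,
\begin{equation}\label{linear}
\sum_{B\in\cM_b}e(B\theta)=\begin{cases}q^be(T^b\theta)&\text{if }|\theta|<q^{-b},\\0&\text{otherwise.}\end{cases}
\end{equation}
The Ramanujan sum $c_Q(H)=\sum_{G\mid(Q,H)}\mu(Q/G)|G|$ satisfies $|c_Q(H)|\leq|(Q,H)|$. For primitive $\chi$ we have $\sum_{Y\bmod R}\chi(Y+H)\overline\chi(Y)=c_R(H)$.

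We also need some \'etale cohomology. A \emph{complex} is a bounded constructible complex of $\overline{\mathbb Q}_\ell$-sheaves, with $\ell\neq p$.

\begin{definition}[Level]
A complex $\cF$ has \emph{level} $d$ if $\dim\operatorname{supp}\mathcal H^j(\cF)\leq d-j$ for all $j$; that is, if $\cF[d]$ is semiperverse.
\end{definition}

\begin{proposition}\label{facts}
The following statements hold.
\begin{enumerate}[(a)]
\item \cite[Section 4.2]{BBD} A complex of level $d$ on a variety of dimension $s$ has $H^j_c=0$ for $j>d+s$. Levels add under external products. Pull-back by a smooth map of relative dimension $v$, and $R\pi_!$ for a map $\pi$ with fibres of dimension at most $v$, raise the level by at most $v$.
\item \cite[Section 1]{La} On a vector space of dimension $v$, the unshifted Fourier transform $\cF\mapsto\widehat\cF$ raises the level by $v$. Applying it twice gives $[-1]^*\cF(-v)[-2v]$, where $[-1]^*$ is pull-back by negation.
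\item \cite[Section 4]{Il} For a family $\cF$ over a strictly henselian trait, with special fibre $\cF_0$, the nearby and vanishing cycles form a triangle $\cF_0\to\Psi\cF\to\Phi\cF$. If the generic fibre has level $d$, then so does $\Psi\cF$. The functor $\Psi$ commutes with smooth pull-back, proper push-forward and external products, and $\Phi$ vanishes on constant families.
\item \cite{De}, \cite[Theorem 12]{Ka} Let $V$ be defined by $O(n)$ equations of bounded degree in $O(n)$ affine variables. Let $\cF$ be the product of an Artin--Schreier sheaf and a Kummer sheaf, each attached to a polynomial of bounded degree. Then $\sum_j\dim H^j_c(V,\cF)\leq\fc^n$. Over $\Fq$, the Frobenius eigenvalues on $H^j_c$ of any variety with such coefficients have modulus at most $q^{j/2}$.
\end{enumerate}
\end{proposition}

\section{An Exponential Sum over Fractions with a Fixed Denominator}

\noindent In this section $r_1,r_2,F\in\cM$ are pairwise coprime, of degrees $\rho_1,\rho_2,f$, and $0\leq a_i\leq b_i$ are integers. We put $r=r_1r_2$, $\rho=\rho_1+\rho_2$ and $m_i=a_i+b_i+\rho_i$, and we assume that
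\begin{equation}\label{hyp}
m_2\leq m_1,\qquad m_1+m_2\leq2n,\qquad f+\tfrac12\rho\leq n.
\end{equation}
For $\lambda_1,\lambda_2\in\Fq^*$, let $E_i(\theta)$ be the sum of $e(\lambda_ir_iAB\theta)$ over $A\in\cM_{a_i}$ and $B\in\cM_{b_i}$. By \eqref{linear},
\begin{equation}\label{Ei}
E_i(\theta)=q^{b_i}\sum_{\substack{A\in\cM_{a_i},\ U\in\cA\\ |r_iA\theta+U|<q^{-b_i}}}e\big(\lambda_iT^{b_i}(r_iA\theta+U)\big).
\end{equation}
Let $E(\theta)$ be obtained by multiplying out $E_1(\theta)E_2(\theta)$ in this form, and deleting the terms in which the two fractions $U/(r_iA)$ are equal. Let $Z_0$ be the set of $\alpha\bmod F$ for which the reduced denominator of $\alpha/F$ has degree at most $\min(a_1,a_1+b_1-f)$.

\begin{theorem}\label{key}
\begin{enumerate}[(i)]
\item If $m_1-m_2\leq n$, then
\[
\sum_{\alpha\bmod F}\Big(E\Big(\frac\alpha F\Big)-\int_{\bT}E\Big)\lesssim q^{\frac{m_1+m_2}2+\frac{3n}4}.
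\]
\item If $m_1-m_2>n$, then the same bound holds for $\sum_{\alpha\notin Z_0}E(\alpha/F)$.
\end{enumerate}
\end{theorem}

\noindent The frequencies of $E$ have degree at most $m_1$, so the sum in (i) vanishes if $m_1<f$. We may therefore assume that $m_1\geq f$. Put
\[
\delta_1=f+a_1-b_1,\qquad\delta=\delta_1+a_2-b_2,\qquad s=\tfrac32n-f+\rho .
\]
By \eqref{hyp} we have $s\geq\frac12(n+3\rho)$. Until the end of the section, $O(1)$ denotes an absolute constant, and polynomials have coefficients in an algebraically closed field $k\supset\Fq$.

Let $\bV$ be the vector space of $\theta=\theta_1T^{-1}+\dots+\theta_{m_1+1}T^{-m_1-1}$. Let $L$ be the space of polynomials $\alpha$ of degree less than $f$, and let $L^\times=L\setminus\{0\}$. Let $g_F:L\to\bV$ send $\alpha$ to the truncation of $\alpha/F$. We use the same name for a subset of $\bV$ and its preimage in $L$.

Let $\Omega_i\subset\bV$ be the closed set on which
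\[
\deg A\leq a_i,\qquad |r_iA\theta+U|<q^{-b_i}
\]
has a solution $(A,U)\neq(0,0)$, and let $\Omega=\Omega_1\cap\Omega_2$. Any two solutions satisfy $|AU'-A'U|<1$, and so are proportional. Hence the solutions are the multiples of one coprime pair $(Q_i,u_i)$, with $Q_i$ monic, by the polynomials of degree at most some $j_i\geq0$. On $\Omega$ put $\kappa=r_1Q_1u_2-r_2Q_2u_1$, and let $\Delta\subset\Omega$ be the closed set where $\kappa=0$. When $\theta=\alpha/F$ we put $N_i=r_iQ_i\alpha+u_iF$. Then
\begin{equation}\label{basic}
\deg Q_i\leq a_i-j_i,\quad \deg N_i<f-b_i-j_i,\quad r_1Q_1N_2-r_2Q_2N_1=\kappa F.
\end{equation}
Note that $N_i=0$ exactly when $Q_i$ is the reduced denominator of $\alpha/F$.

We will use the following remark in several dimension counts. The pair $(Q_i,N_i)$ determines $\alpha$ up to $\deg G$ parameters, where $G=(Q_i,F)$. This $G$ is one of finitely many divisors of $F$, and it divides both $Q_i$ and $N_i$. Similarly, $(Q_1,N_1,Q_2,N_2)$ determines $\alpha$ up to $\deg G$ parameters, where $G=(Q_1,Q_2,F)$ divides all four polynomials and $\kappa$.

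The sums in Theorem \ref{key} depend only on $\lambda_1/\lambda_2$. It is therefore enough to bound them after summing over $\lambda_1,\lambda_2$ against $\eta(\lambda_1/\lambda_2)$, for each character $\eta$ of $\Fq^*$. Let $\cE_i$ be the complex on $\bV$ attached to the resulting sum over $(A,U,\lambda_i)$ in \eqref{Ei}, without the factor $q^{b_i}$. That is, $\cE_i$ is the direct image with compact supports of the corresponding rank one sheaf. It is supported on $\Omega_i$, and its stalks lie in degrees at most $2j_i+2$. Under scalars, $\cE_1$ and $\cE_2$ transform by inverse Kummer sheaves.

Let $\cE$ be the extension by zero of $\cE_1\otimes\cE_2$ from $\bV\setminus\Delta$; it corresponds to $q^{-b_1-b_2}E$. Let $\cE_1^\circ$ be the extension by zero of $g_F^*\cE_1$ from $L\setminus Z_0$.

\begin{lemma}\label{dims}
Fix $j_1,j_2$ and put $j=j_1+j_2$. The following bounds hold up to $O(1)$.
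\begin{enumerate}[(a)]
\item The $\alpha\in\Omega_1\setminus Z_0$ with this $j_1$ form a set of dimension at most $\delta_1-2j_1$.
\item The $\alpha\in\Omega\setminus\Delta$ with these $j_1,j_2$ form a set of dimension at most
\[
\begin{cases}
\max\big(\delta-2j,\ \tfrac12(\delta+\rho)-j\big)&\text{where }N_1N_2\neq0,\\
a_1+a_2-b_2-j_1-2j_2&\text{where }N_1=0,\\
a_1+a_2-b_1-2j_1-j_2&\text{where }N_2=0.
\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $N_1\neq0$, count the pairs $(Q_1,N_1)$. If $N_1=0$, the dimension is at most $\deg Q_1=a_1-j_1$, and $\alpha\notin Z_0$ gives $b_1+j_1<f$.

(b) Suppose that $N_1N_2\neq0$, and let $G=(Q_1,Q_2,F)$. By symmetry we may suppose that the degree bound given by \eqref{basic} for $r_1Q_1N_2$ is at least that for $r_2Q_2N_1$. The degree bounds for $\kappa/G$ and $Q_2N_1/G^2$ then add up to at most $\delta+\rho_1-2j-3\deg G$. Each of these two polynomials determines the other modulo $r_1$. Choosing first the one with the smaller bound, we see that the pair has at most
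\[
\max\big(\delta-2j,\ \tfrac12(\delta+\rho_1)-j\big)-\deg G+O(1)
\]
parameters. It determines the non-zero products $Q_1N_2$ and $Q_2N_1$, and hence their factors up to finitely many choices. This gives the first bound.

If $N_1=0$, then $Q_1\mid F$ has degree $a_1-j_1$, and $N_2$ is a non-zero multiple of $F/Q_1$. Counting the pairs $(Q_2,N_2)$ gives the second bound. The third is symmetric.
\end{proof}

\begin{corollary}\label{levels}
Up to $O(1)$, the complexes $\cE_1^\circ$, $\cE_2$ and $\cE$ have levels $\delta_1$, $\dim\bV+a_2-b_2$ and $\dim\bV+\delta-f$ respectively. Moreover, let $Y\subset L$ be locally closed of dimension at most $s+O(1)$, and in case (ii) suppose that $Y$ does not meet $Z_0$. Then $H_c^i(Y,g_F^*\cE)=0$ for $i>\delta+s+O(1)$.
\end{corollary}

\begin{proof}
The level of $\cE_1^\circ$ comes from Lemma \ref{dims}(a). The proof of that lemma did not use \eqref{hyp}, so we may also apply it, and part (a) with the indices exchanged, to an $F$ of very large degree. Then $g_F$ is surjective, $Z_0$ is empty, and $\delta-2j$ dominates the other bounds in (b). This gives the levels of $\cE_2$ and $\cE$.

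For the last claim, we check that each relevant bound in (b) is at most $\delta-2j$ or at most $\frac12(\delta+s)-j$. For the first bound use $\rho\leq s$, and for the third use $a_2+b_2-f\leq s$. For the second, use $b_1+j_1<f$ outside $Z_0$, and $a_1+b_1-f\leq s$ in case (i). So the part of $Y\cap\Omega\setminus\Delta$ with a given $j$ has dimension at most $\frac12(\delta+s)-j+O(1)$. The stalks there lie in degrees at most $2j+4$, and the claim follows.
\end{proof}

\noindent The next lemma bounds the dimension of families of rational functions with many repeated zeros and poles, uniformly in the characteristic.

\begin{lemma}\label{rational}
Let $S\subset\mathbb P^1(k)$ be finite, and let $\mathfrak m$ be an effective divisor of degree $f_0$ supported on $S$. Consider the rational functions $\varrho\equiv1\bmod\mathfrak m$ with prescribed orders on $S$, and with exactly $\nu$ other zeros and poles, of prescribed multiplicities $e_1,\dots,e_\nu$. Let $\sigma=\sum e_i$, and let $l$ be the number of $e_i\geq2$. These functions form a family of dimension at most
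\[
\max\big(0,\ \tfrac12(\sigma-f_0),\ \sigma-f_0-l\big)+O(1).
\]
If $\nu\leq f_0$, then the third entry may be omitted.
\end{lemma}

\begin{proof}
Near a given member, choose the coordinate $T$ so that $S$ and the other zeros and poles $y_i$ are finite. Let $p_i$ be the largest power of $p$ dividing $e_i$, and let $\nu_1$ be the number of $i$ with $p_i=1$. Take the leading coefficient of $\varrho$ and the $y_i^{p_i}$ as coordinates on the family. Then $\dot\varrho\mapsto\dot\varrho/\varrho$ embeds the tangent space as a space $\cW$ of functions
\[
\varphi=c_0+\sum_ic_i(T-y_i)^{-p_i}
\]
that vanish on $\mathfrak m$. Counting poles and zeros gives $\dim(\cW+T\cW)\leq\max(0,\sum p_i-f_0)+2$. If both $\varphi$ and $T\varphi$ lie in $\cW$, then the principal part of $(T-y_i)\varphi$ at $y_i$ shows that $c_i=0$ whenever $p_i>1$. Hence $\dim(\cW\cap T\cW)\leq\max(0,\nu_1-f_0)+1$. These two dimensions add up to $2\dim\cW$. The result follows from $\nu_1\leq\sum p_i\leq\sigma$ and $\nu_1+\sum p_i\leq2\sigma-2l$.
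\end{proof}

\noindent We now describe the local structure of our complexes. They are geometric Eisenstein series in the spirit of Laumon \cite{La2}, and so come from stacks of bundles.

For integers $m\geq m'$, let $\mathcal K\subset\mathrm{SL}_2(k((1/T)))$ be the group of matrices whose diagonal entries are $\equiv1\bmod 1/T$, whose upper right entry has degree at most $-m-2$, and whose lower left entry has degree at most $m'$. Let $\cB(r,m,m')$ be the stack of $\mathrm{SL}_2$-bundles on $\mathbb P^1$ with a $\Gamma_0(r)$-structure and a $\mathcal K$-structure at infinity. It is a smooth algebraic stack \cite{He}, whose points are the double cosets $\Gamma_0(r)\backslash\mathrm{SL}_2(k((1/T)))/\mathcal K$. Put
\[
\cB=\cB(r,m_1,m_2),\qquad\cB_i=\cB(1,a_i+b_i,a_i+b_i),\qquad \mathbf n(\theta)=\begin{pmatrix}1&\theta\\0&1\end{pmatrix}.
\]
We map $\bV$ to $\cB$ by $\mathbf n(\theta)$, and to $\cB_i$ by $\mathbf n(r_i\theta)$. The conditions and the phase in \eqref{Ei} can be read from the row vector $(r_iA,U)\mathbf n(\theta)$, or from $(A,U)\mathbf n(r_i\theta)$. They are unchanged when that vector is multiplied by the relevant $\mathcal K$, and so is the condition that two vectors are proportional. Thus $\cE$ is pulled back from $\cB$, and $\cE_i$ from $\cB_i$.

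The first order deformations of the point $\mathbf n(\theta)$ of $\cB(r,m,m')$ form the quotient of $\mathfrak{sl}_2(k((1/T)))$ by the sum of the Lie algebras of $\Gamma_0(r)$ and $\mathbf n(\theta)\mathcal K\mathbf n(\theta)^{-1}$. Write a linear form on this quotient as $\left(\begin{smallmatrix}y&x\\z&-y\end{smallmatrix}\right)\mapsto\Res(\gamma_2x-\gamma_1y-\gamma_0z)$. We find that these \emph{covectors} are the polynomials $\varphi(X)=\gamma_2X^2+\gamma_1X+\gamma_0$ with $\gamma_2,\gamma_1,r\gamma_0\in k[T]$ and
\begin{equation}\label{cov}
\deg\gamma_2\leq m,\qquad\deg\varphi'(\theta)\leq-1,\qquad\deg\varphi(\theta)\leq-m'-2.
\end{equation}
The value of $\varphi$ on a tangent vector $\dot\theta$ is $\Res(\gamma_2\dot\theta)$. A map from a smooth variety to one of our stacks is smooth at a point exactly when no non-zero covector vanishes on the tangent space there.

At a point of $\Omega_i$, the covectors of $\cB_i$ are
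\begin{equation}\label{nilp}
\varphi(X)=\omega_i(Q_iX+u_i)^2,\qquad\omega_i\in k[T],\quad\deg\omega_i\leq h_i:=b_i-a_i+2j_i.
\end{equation}
Indeed, expanding about $r_i\theta$ and using \eqref{cov} shows that $Q_i^2\varphi(-u_i/Q_i)$ and the discriminant of $\varphi$ are polynomials of negative degree. So $-u_i/Q_i$ is a double root, and \eqref{cov} then becomes the bound for $\deg\omega_i$. By \eqref{basic} we have $\deg(\omega_iQ_iN_i)<f$.

Let $\Sigma\subset L$ be the closed set on which the reduced denominator $Q$ of $\alpha/F$ satisfies $\deg Q\leq a_1$ and $\deg\operatorname{lcm}(F,Q^2)\leq a_1+b_1$. It contains $Z_0$, and it equals $Z_0$ when $F$ is square-free. We note that
\begin{equation}\label{offSigma}
L\to\cB_1\text{ is smooth on }\Omega_1\setminus\Sigma.
\end{equation}
For if $F\mid\omega_1Q_1^2$ with $\omega_1\neq0$, then $F\mid\omega_1Q_1N_1$. Hence $N_1=0$ and $\alpha\in\Sigma$.

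On $\Sigma$ we use a symmetry instead. For $\deg K\leq a_1+b_1-f$, put
\[
K\cdot\alpha=\alpha(1+r_1K\alpha)^{-1}\bmod F
\]
wherever this is defined. Index the terms of \eqref{Ei} for $E_1(\alpha/F)$ by $A$ and $N=r_1A\alpha+UF$. The substitution $(A,N)\mapsto(A+KN,N)$ matches them with the terms for $K\cdot\alpha$, and preserves the phase. The denominator of $\alpha/F$ is also preserved. So $\cE_1^\circ$ is \emph{invariant}, in the sense that its pull-backs under the smooth maps $(K,\alpha)\mapsto K\cdot\alpha$ and $(K,\alpha)\mapsto\alpha$ are isomorphic. This also holds in families of $F$.

\begin{proposition}\label{exceptional}
There is a closed cone $Z\subset L$, of dimension at most $s+O(1)$, such that every $\alpha\in\Omega\setminus Z$ is of one of the following types:
\begin{enumerate}[(A)]
\item $\alpha\notin\Delta\cup\Sigma$, and $L\to\cB_1\times\cB_2$ is smooth at $\alpha$;
\item $\alpha\in\Sigma\setminus\Delta$, and the map sending $K$ to the image of $K\cdot\alpha$ in $\cB_2$ is smooth at $K=0$;
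\item $\alpha\in\Delta\setminus\Sigma$, and $L\to\cB$ is smooth at $\alpha$.
\end{enumerate}
We may take $Z\supset Z_0$ in case (i), and $Z\supset\Delta$ in case (ii).
\end{proposition}

\begin{proof}
The set where $N_2=0$ has dimension at most $a_2\leq\frac12n$, and it contains $\Delta\cap\Sigma$. We put it in $Z$, and assume from now on that $N_2\neq0$. In case (i) we have $\dim Z_0\leq a_1+b_1-f\leq s$. We now bound the three sets on which smoothness fails. All dimensions below are up to $O(1)$.

\case{A} Here $r_1\omega_1Q_1^2+r_2\omega_2Q_2^2\equiv0\bmod F$ for some $\omega_1,\omega_2$ as in \eqref{nilp}, not both zero. Multiplying by $\alpha$ and comparing degrees gives
\[
W:=\omega_2Q_2N_2=-\omega_1Q_1N_1.
\]
By \eqref{offSigma} we have $\omega_2\neq0$. So $W\neq0$, and $\deg W<f$.

Fix $G=(Q_1,Q_2,F)$ and $H=(Q_1N_2/G^2,F/G)$, which also equals $(Q_2N_1/G^2,F/G)$. By \eqref{basic},
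\[
\varrho:=\frac{r_1Q_1N_2}{r_2Q_2N_1}\equiv1\bmod\frac F{GH}.
\]
Let $S$ consist of $\infty$ and the zeros of $rF$. Since $G^4H^2\mid W^2$, the polynomial $W$ has fewer than $f_0=\deg(F/GH)$ zeros outside $S$. These include all zeros and poles of $\varrho$ outside $S$.

Suppose that exactly $\nu_0$ points outside $S$ are zeros of $Q_1Q_2N_1N_2$ that cancel in $\varrho$. Lemma \ref{rational} applies with $\nu\leq f_0$ and $\sigma\leq2f-4\deg G-2\deg H-2\nu_0$. Adding $\nu_0$ parameters for these points, and $\deg G$ for $\alpha$, we obtain the bound $\max(\nu_0+\deg G,\frac12f)$.

The $\nu_0$ points are zeros of both $\kappa/G$ and $Q_2N_1/G$. Also,
\[
\deg\kappa\leq\max(\rho_1+a_1-b_2,\ \rho_2+a_2-b_1),\qquad\deg(Q_2N_1)\leq f+a_2-b_1.
\]
Now $(\rho_1+a_1-b_2)+(f+a_2-b_1)\leq f+\rho$, and $m_2\leq m_1$ gives $\rho_2+a_2-b_1\leq\frac12\rho$. Hence $\nu_0+\deg G\leq\frac12(f+\rho)\leq s$.

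\case{B} The derivative of $K\cdot\alpha$ at $K=0$ is $-r_1\alpha^2K$. So there is an $\omega_2\neq0$ with $\Res(r\omega_2Q_2^2\alpha^2K/F)=0$ for all $K$. On $\Sigma$ we have
\[
\deg\frac F{(F,\alpha^2)}=\deg\operatorname{lcm}(F,Q_1^2)-f\leq a_1+b_1-f,
\]
so $\alpha^2K$ runs over all multiples of $\alpha^2$ modulo $F$. Therefore $F\mid\omega_2N_2^2$, and $\deg(F,N_2)\geq\frac12(f-h_2)$. Counting the pairs $(Q_2,N_2)$ gives the bound $(f-h_2)-\frac12(f-h_2)\leq\frac12f$.

\case{C} On $\Delta$, write $u_1/(r_1Q_1)=u_2/(r_2Q_2)=u/Q$ in lowest terms, and put $N=Q\alpha+uF$. Fix $t_i=(r_i,Q)$ and $G=(Q,F)=(Q,N)$. Then $Q_i=Q/t_i$ and $N_i=r_iN/t_i$, and $(Q,N)$ determines $\alpha$ up to $\deg G$ parameters. We have $N\neq0$ and
\begin{equation}\label{QN}
\deg Q\leq a_2+\rho_2\leq\tfrac12(m_2+\rho_2),\qquad\deg N<f-b_1\leq f-\tfrac12(m_1-\rho_1).
\end{equation}
In case (ii) this shows that the whole of $\Delta$ has dimension at most $\frac12(n+\rho)\leq s$.

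In general, let $\varphi\neq0$ be a covector of $\cB$ that vanishes on $L$. Then $\gamma_2=KF$ with $\deg K\leq m_1-f$. So $\varphi'(\alpha/F)$ is a polynomial, and it vanishes by \eqref{cov}. Also $\varphi(\alpha/F)=K'/(rF)$ for a polynomial $K'$ of degree at most $f+\rho-m_2-2$, and $(K,K')\neq(0,0)$. The condition $r\varphi(0)\in k[T]$ says that $F\mid rK\alpha^2+K'$. Multiplying by $Q_1Q_2$ gives
\[
KN_1N_2+K'Q_1Q_2=WF
\]
for some polynomial $W$. Since $\deg N_2\leq\deg N_1+\rho_2$ and $\deg Q_1\leq\deg Q_2+\rho_2$, both terms on the left have degree less than $f+\rho$. So $W$ has at most $\rho$ parameters.

If $W=0$, then $(QN/G)^2$ divides the non-zero polynomial $rKN^2=-K'Q^2$, which has degree less than $f+2\rho$. This gives the bound $\frac12f+\rho\leq s$.

Now fix $W\neq0$. It suffices to prove the bound $\frac12(n+\rho)$ for this $W$. If $K=0$ or $K'=0$, then one of $Q,N$ is determined up to a scalar and finitely many choices. The bound then follows from \eqref{QN}, because $m_2\leq n$ and $m_1\geq f$. Otherwise put $\varrho=-KN_1N_2/(K'Q_1Q_2)$. This has degree $d\leq f+\rho-2\deg G$, and $\varrho-1=-WF/(K'Q_1Q_2)$. Let $S$ consist of $\infty$ and the zeros of $rWF$. The divisor of zeros of $\varrho-1$ has degree $d$ and is supported on $S$, so there are finitely many possibilities for it. By Lemma \ref{rational}, with $f_0=d$ and $\sigma\leq2d$, the function $\varrho$ has at most $\max(\frac12d,d-l)$ parameters. The zeros of $QN$ outside $S$ lie among the $l$ multiple zeros and poles of $\varrho$. Hence $(Q,N)$ has at most $\min(l,\max(\frac12d,d-l))\leq\frac12d$ parameters, and $\alpha$ has at most $\frac12(f+\rho)$.
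\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The complexes on $L^\times$ whose cohomology we take below are built, by taking cones, from complexes that are pulled back from $\mathbb P(L)$ locally over $\mathbb P(L)$. For families of this kind, $\Psi$ commutes with the direct image with compact supports to $\mathbb P(L)$, by the projection formula. It therefore commutes with $R\Gamma_c(L^\times,\cdot)$.

Call such a complex $\cF$ \emph{good} if there is a closed cone $Y$, of dimension at most $s+O(1)$, such that $\cF$ has level $\delta+O(1)$ on $L^\times\setminus Y$ and
\[
H^j_c(L^\times\setminus Y,\cF)=0\qquad\text{for }j>\delta+s+O(1).
\]
By Proposition \ref{facts}(a), we may always enlarge $Y$ within this dimension bound. So goodness is unaffected by changing $\cF$ on such a cone, and if two terms of a triangle are good then so is the third. The constants $O(1)$ will increase only a bounded number of times.

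Suppose that a family over a trait has a good geometric generic fibre. Replace that fibre by its extension by zero from $L^\times\setminus Y$. This changes $\Psi\cF$ only on a cone of dimension at most $s+O(1)$. After the change, $\Psi\cF$ has level $\delta+O(1)$ and no cohomology above degree $\delta+s+O(1)$. Thus $\Psi\cF$ is good, and we conclude:
\begin{equation}\label{principle}
\text{if the generic fibre and $\Phi\cF$ are good, then the special fibre is good.}
\end{equation}

\step{1} We begin with a generic linear map $g:L\to\bV$. Put $v=\dim\bV$. Let $\cG$ have level $d_1$ on $L^\times$, and let $\cF$ have level $v+d_2$ on $\bV$, with $R\Gamma_c(\bV,\cF)=0$. We claim that, for generic $g$, the complex $\cG\otimes g^*\cF$ has level $d_1+d_2$, and that its compactly supported cohomology vanishes above degree $d_1+d_2+1$.

The first claim holds because $(\alpha,g)\mapsto(\alpha,g\alpha)$ is smooth. For the second, note that $\widehat\cF$ vanishes at $0$. Let $\pi:L^\times\times(\bV^*\setminus\{0\})\to L\otimes\bV^*$ be the tensor product map, whose fibres have dimension at most $1$. By Fourier inversion, the complex on $\Hom(L,\bV)$ with stalks $R\Gamma_c(L^\times,\cG\otimes g^*\cF)$ is, up to a sign and a Tate twist, the Fourier transform of $R\pi_!(\cG\boxtimes\widehat\cF)[2v]$. By Proposition \ref{facts}(a,b) it has level $d_1+d_2+1+\dim\Hom(L,\bV)$, which proves the claim.

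Below, to \emph{let $g$ tend to $g_F$} means to use the trait at $g_F$ of a general line through $g_F$.

\step{2} We have $R\Gamma_c(\bV,\cE_2)=0$. Indeed, for fixed $A$ and $\lambda_2$, the $\theta$ in \eqref{Ei} form a vector space on which the phase is a non-zero linear form.

Let $\cG$ be an invariant complex on $L^\times$, of level $\delta_1+O(1)$, that transforms under scalars as $\cE_1^\circ$ does. By Step 1 and Corollary \ref{levels}, $\cG\otimes g^*\cE_2$ is good for generic $g$. Let $g$ tend to $g_F$. By invariance, the pull-back of this family under $(K,\alpha)\mapsto K\cdot\alpha$ is the pull-back of $\cG\boxtimes\cE_2$ under
\begin{equation}\label{product}
(K,\alpha)\longmapsto\big(\alpha,\ g(K\cdot\alpha)\big)\in L^\times\times\cB_2.
\end{equation}
When $g=g_F$ and $\alpha$ is of type (B), this map is smooth at $(0,\alpha)$. So the vanishing cycles are zero at such $\alpha$. They are also zero outside $\Omega_2$. By \eqref{principle} and Proposition \ref{exceptional},
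\begin{equation}\label{onSigma}
\text{if $\cG$ is supported on $\Sigma$, then $\cG\otimes g_F^*\cE_2$ is good.}
\end{equation}

In case (ii), take instead $\cG=\cE_1^\circ$. Near a point of type (A), the family is a smooth pull-back of a constant family on $\cB_1\times\cB_2$, so there are no vanishing cycles there either. As $\Delta\subset Z$, there are no points of type (C). Hence $\cE_1^\circ\otimes g_F^*\cE_2$ is good. So is the extension by zero of $g_F^*\cE$ from $L^\times\setminus Z_0$, which differs from it only on $\Delta$.

\step{3} We turn to case (i). Define $\cE'$ by the triangle
\[
\cE'\to\cE\to R\Gamma_c(\bV,\cE)(v)[2v],
\]
in which the last term is constant on $\bV$ and the last map is the adjunction. The trace function of $\cE'$ is that of $\cE$ minus its mean. Also, $R\Gamma_c(\bV,\cE')=0$, and all three terms have level $v+\delta-f+O(1)$. By Step 1 with $\cG$ constant, $g^*\cE'$ is good for generic $g$.

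Suppose that $F$ is square-free. Then $\Sigma=Z_0\subset Z$, so there are no points of type (B). Let $g$ tend to $g_F$. Near a point of type (A) or (C), the family $g^*\cE$ is a smooth pull-back of a constant family on $\cB_1\times\cB_2$ or on $\cB$. So $\Phi(g^*\cE')=\Phi(g^*\cE)$ is supported on $Z$, and $g_F^*\cE'$ is good.

\step{4} Now let $F$ be arbitrary, still in case (i). Take a family $F_t$ of monic polynomials over a trait, with special fibre $F$ and square-free generic fibre. Step 3 holds over any algebraically closed field, so the generic fibre of $g_{F_t}^*\cE'$ is good.

Let $\cG=\Phi(\cE_1^\circ)$, formed in this family. It has level $\delta_1+O(1)$ by Corollary \ref{levels}, and it is supported on $\Sigma$ by \eqref{offSigma}. Since $\Phi$ commutes with smooth pull-back, $\cG$ is invariant and transforms under scalars as $\cE_1^\circ$ does. So $\cG\otimes g_F^*\cE_2$ is good, by \eqref{onSigma}.

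Outside $Z\cup\Delta$ there is a natural map
\[
\cG\otimes g_F^*\cE_2\longrightarrow\Phi(g_{F_t}^*\cE).
\]
It is an isomorphism at points of type (B), because \eqref{product} is smooth there and $\Psi$ commutes with external products. Both sides vanish at points of types (A) and (C), and outside $\Omega$. Thus the two complexes agree outside $Z$, and $\Phi(g_{F_t}^*\cE')$ is good. By \eqref{principle}, $g_F^*\cE'$ is good.

\step{5} By the last part of Corollary \ref{levels}, we may restore the cone $Y$ that was removed in the definition of goodness. So $H^j_c(L^\times,g_F^*\cE')$ in case (i), and $H^j_c(L^\times\setminus Z_0,g_F^*\cE)$ in case (ii), vanish for $j>\delta+s+O(1)$.

To bound the other groups, stratify $L$ by the reduced denominator $Q$ of $\alpha/F=u/Q$. There are at most $2^n$ strata, and each is the affine variety $uu'\equiv1\bmod Q$. Over a stratum, or over $\bV$, the tuples $(\theta,A_i,U_i,\lambda_i^{\pm1})$ that define $\cE$ form the difference of two varieties as in Proposition \ref{facts}(d). So the total dimension of the cohomology is at most $\fc^n$. By the trace formula, the terms with $\alpha\neq0$ contribute
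\[
\lesssim q^{b_1+b_2+\frac{\delta+s}2}=q^{\frac{m_1+m_2}2+\frac{3n}4}.
\]
The term $\alpha=0$ is negligible, since $E(0)=0$ and $\int_\bT|E|\leq\|E_1\|_2\|E_2\|_2\lesssim q^{(m_1+m_2)/2}$.
\end{proof}

\section{Further Preliminary Results}

\noindent From now on $n$ is large. We call $\xi$ \emph{separated} if the four numbers $n\big|\log|\xi_i|\big|$ are $1,2,3,4$ in some order. Then $|\xi_i|^{O(n)}\asymp1$, and $|1-\xi_i^{\pm1}\xi_j^{\pm1}|\gg1/n$ for $i\neq j$. Put
\[
\tau_1(X)=\sum_{AB=X}\xi_1^{\deg A}\xi_2^{\deg B},\qquad\tau_2(Y)=\sum_{CD=Y}\xi_3^{\deg C}\xi_4^{\deg D},
\]
with the value $0$ when the argument is not a polynomial. For $\lambda\in\Fq^*$ and $m_1,m_2\in\mathbb Z$, let $V_\lambda(H)$ be the measure of the set of $Y\in T^{m_2}(1+\bT)$ with $H+\lambda Y\in T^{m_1}(1+\bT)$. When $m_1,m_2\geq0$, this is the number of $(X,Y)\in\cM_{m_1}\times\cM_{m_2}$ with $X-\lambda Y=H$. Define
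\begin{align*}
\cS_\lambda&=\sum_{\substack{X\in\cM_{m_1},\ Y\in\cM_{m_2}\\X\neq\lambda Y}}\tau_1(X)\tau_2(Y)\Pi(X,\lambda Y),\\
\mathfrak S(H)&=\zeta_R\Big(\frac{\xi_2}{\xi_1}\Big)\zeta_R\Big(\frac{\xi_4}{\xi_3}\Big)\sum_{\substack{Q\in\cM\\(Q,R)=1}}\frac{c_Q(H)}{|Q|^2}\Big(\frac{\xi_2\xi_4}{\xi_1\xi_3}\Big)^{\deg Q},\\
\cT_\lambda&=\sum_{\mathrm{sym}}\xi_1^{m_1}\xi_3^{m_2}\sum_{H\neq0}V_\lambda(H)\mathfrak S(H)\,\frac{\phi^*(R)c_R(H)}{|R|}.
\end{align*}
Here $\sum_{\mathrm{sym}}$ is the sum of the four terms obtained from the exchanges $\xi_1\leftrightarrow\xi_2$ and $\xi_3\leftrightarrow\xi_4$.

\begin{proposition}\label{offdiag}
Let $\xi$ be separated, and let $m_1,m_2\geq0$ satisfy $m_1+m_2\leq2n$. Then, up to an error $\lesssim q^{(m_1+m_2)/2+3n/4}$, the sum $\cS_\lambda$ equals $\cT_\lambda$ if $|m_1-m_2|\leq n$, and equals $0$ otherwise.
\end{proposition}

\begin{proof}
By symmetry we may assume that $m_2\leq m_1$. Let $\cO$ be the product of the completions of $\cA$ at the primes dividing $R$, with its Haar probability measure. Let $X_R$ denote the monic part of $X$ composed of these primes. For a weight $w$ on $\cO^2$ put
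\begin{align*}
\cS(w)&=\sum_{X\neq\lambda Y}\tau_1(X/X_R)\tau_2(Y/Y_R)w(X,\lambda Y),\\
\cT(w)&=\sum_{\mathrm{sym}}\xi_1^{m_1}\xi_3^{m_2}\sum_{H\neq0}V_\lambda(H)\mathfrak S(H)\int_\cO\frac{w(Y+H,Y)\,dY}{\xi_1^{\deg(Y+H)_R}\xi_3^{\deg Y_R}},\\
\cT'(w)&=\sum_{\xi_1\leftrightarrow\xi_2}(q\xi_1)^{m_1}\zeta_R\Big(\frac{\xi_2}{\xi_1}\Big)\sum_{Y\in\cM_{m_2}}\tau_2(Y/Y_R)\int_\cO\frac{w(X,\lambda Y)\,dX}{\xi_1^{\deg X_R}}.
\end{align*}
These are linear in $w$. We have $\cS(\Pi)=\cS_\lambda$, $\cT(\Pi)=\cT_\lambda$ and $\cT'(\Pi)=0$.

\step{1} We first reduce to the weights
\begin{equation}\label{weights}
w(X,Y)=\tau_1(X_R/r_1)\,\tau_2(Y_R/r_2)\,\mathbf 1_{F\mid X-Y},\qquad F\mid R,\quad r_1,r_2\mid R^2.
\end{equation}
Put $S=(r_1,r_2)$ and $F'=F/(F,S)$. We call $w$ \emph{admissible} if $r_1r_2/S^2$ is cube-free and coprime to $F'$. In that case $(r_1/S,r_2/S,F')$ satisfies the last condition in \eqref{hyp}.

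We claim that $\mathbf 1_{(XY,R)=1}\mathbf 1_{F\mid X-Y}$ is a linear combination of admissible weights with the same $F$, whose coefficients have total size $\lesssim1$. This can be checked one prime $P\mid R$ at a time. Let $P^e\,\|\,F$, and write $\tau_{i,P}$ for the $P$-part of $\tau_i$. If $e=0$, we use
\[
\mathbf 1_{P\nmid X}=\tau_{1,P}(X)-\tau_1(P)\tau_{1,P}(X/P)+(\xi_1\xi_2)^{\deg P}\tau_{1,P}(X/P^2)
\]
and its analogue for $Y$. If $e\geq1$, define $\sum_j\beta_jz^j=\big(\sum_j\tau_1(P^j)\tau_2(P^j)z^j\big)^{-1}$. When $P^e\mid X-Y$, the function
\[
\sum_{j<e}\beta_j\tau_{1,P}(X/P^j)\tau_{2,P}(Y/P^j)
\]
equals $\mathbf 1_{P\nmid XY}$, unless $P^e$ divides both $X$ and $Y$. We subtract its value in that case, using
\begin{multline*}
\mathbf 1_{P^e\mid X}\tau_{1,P}(X/P^j)=\tau_1(P^{e-j})\tau_{1,P}(X/P^e)\\
-(\xi_1\xi_2)^{\deg P}\tau_1(P^{e-j-1})\tau_{1,P}(X/P^{e+1})
\end{multline*}
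and its analogue for $Y$. This proves the claim.

By \eqref{orth}, it now suffices to take $w$ admissible and to bound $|F|(\cS(w)-\cT(w))$ when $m_1-m_2\leq n$, and $|F|(\cS(w)-\cT'(w))$ otherwise.

\step{2} Let $\rho_i=\deg r_i$. For $x\in\Fq(T)/\cA$, let $Q_i$ be the denominator of $r_ix$, and put
\[
\varpi_1(x)=\sum_{\xi_1\leftrightarrow\xi_2}\frac{\xi_1^{m_1-\rho_1}}{1-\xi_2/\xi_1}\,\frac{(\xi_2/\xi_1)^{\deg Q_1}}{|r_1Q_1|}.
\]
Define $\varpi_2$ in the same way. We need two properties. First, summing a geometric series gives
\begin{equation}\label{geom}
\frac1{|r_1Q_1|}\sum_{\substack{a+b=m_1-\rho_1\\a,b\geq\deg Q_1}}\xi_1^a\xi_2^b=\begin{cases}\varpi_1(x)&\text{if }2\deg Q_1\leq m_1-\rho_1,\\0&\text{otherwise.}\end{cases}
\end{equation}
Second, we have
\[
\tau_1(X_R/r_1)\xi_1^{-\deg X_R}=\xi_1^{-\rho_1}\sum_{B\mid R^\infty}(\xi_2/\xi_1)^{\deg B}\mathbf 1_{r_1B\mid X}.
\]
So, for $x\in\cA[1/R]/\cA$, the number $\varpi_1(x)$ is the Fourier coefficient at $x$ of the following function on $\cO$:
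\begin{equation}\label{model}
\sum_{\xi_1\leftrightarrow\xi_2}\zeta_R(\xi_2/\xi_1)\,\xi_1^{m_1-\deg X_R}\,\tau_1(X_R/r_1).
\end{equation}

In the next two steps we split $\tau_1$ and $\tau_2$ according to the degrees $a_i\leq b_i$ of the two factors. We use the sums $E_1,E_2,E$ with $(\lambda_1,\lambda_2)=(1,-\lambda)$.

\step{3} Suppose that $m_1-m_2\leq n$. We must sum the Fourier coefficients of $E_1E_2$ over the non-zero multiples $H$ of $F$. The contribution of $E$ is $|F|^{-1}\sum_{\alpha\bmod F}(E(\alpha/F)-\int_\bT E)$. This is unchanged when $(r_1,r_2,F)$ is replaced by $(r_1/S,r_2/S,F')$, which lowers each $m_i$ by $\deg S$. As $|F|\leq|SF'|$, Theorem \ref{key}(i) shows that this contribution is acceptable.

By \eqref{linear}, the term $(A,U)$ of \eqref{Ei} equals $|r_iA|^{-1}\sum_{X\in\cM_{m_i}}e(\lambda_iX(\theta-x))$, where $x=-U/(r_iA)$. So the Fourier coefficient of $E_1E_2-E$ at $H$ is
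\[
V_\lambda(H)\sum_{x:\ \deg Q_i\leq a_i}\frac{e(-Hx)}{|r_1Q_1r_2Q_2|}.
\]
We sum over the degrees using \eqref{geom}, and then extend the sum to all $x$. If $x$ has denominator $Q$, then $|r_iQ_i|\geq|Q|$ for both $i$. For the added terms we also have $|r_iQ_i|\geq q^{m_2/2}$ for some $i$. So the added terms contribute
\[
\lesssim V_\lambda(H)\sum_{Q\in\cM}\frac{|(Q,H)|\,|Q|^{O(1/n)}}{|Q|\max(|Q|,q^{m_2/2})}\lesssim q^{m_2/2}.
\]
Summing over $H$ and multiplying by $|F|$ gives $\lesssim q^{m_1+m_2/2}$. This is acceptable, as $m_1\leq\frac32n$. We are left with
\[
\sum_{F\mid H\neq0}V_\lambda(H)\sum_x\varpi_1(x)\varpi_2(x)e(-Hx).
\]
Split $x$ into its part in $\cA[1/R]/\cA$ and its part with denominator coprime to $R$. By \eqref{model} and Parseval's identity on $\cO$, the last display equals $\cT(w)$.

\step{4} Suppose that $m_1-m_2>n$, so that $X\neq\lambda Y$ automatically. Dividing $X$ and $Y$ by $S$, in both $\cS(w)$ and $\cT'(w)$, reduces us to the case where $r_1,r_2,F$ are pairwise coprime. Now $|F|\cS(w)$ is made up of the sums $\sum_{\alpha\bmod F}E_1E_2(\alpha/F)$. Errors $\lesssim q^{f+m_2}$ are acceptable in this range. Theorem \ref{key}(ii) disposes of $E$ at the $\alpha\notin Z_0$.

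If $E_1E_2-E$ is non-zero at $\alpha/F$, then $\alpha/F$ is within distance less than $q^{-m_1}$ of a fraction $x$ whose denominator $Q$ has degree at most $m_2$, and $|E_i|\leq q^{m_i}/|r_iQ_i|\leq q^{m_i}/|Q|$. For each $Q$ there are at most $|QF|q^{-m_1}$ such pairs $(\alpha,x)$ with $\alpha/F\neq x$. These contribute $\lesssim q^{f+m_2}$. If $\alpha/F=x$ and $\alpha\notin Z_0$, then $Q\mid F$ and $|E_1|\leq q^f$, so these terms also contribute $\lesssim q^{f+m_2}$.

For $\alpha\in Z_0$, with denominator $Q$, we have $E_1(\alpha/F)=q^{m_1}/|r_1Q|$. By \eqref{geom}, these $\alpha$ contribute in total
\[
q^{m_1}\sum_{\alpha}\varpi_1(\alpha/F)\sum_{Y\in\cM_{m_2}}\tau_2(Y/r_2)e(-\lambda Y\alpha/F),
\]
where $\alpha$ is restricted by $\deg Q\leq m_1-\rho_1-f$. For the other $Q\mid F$ we have $q^{m_1}\varpi_1\lesssim q^f$ and $\sum_Y|c_Q(Y)|\lesssim q^{m_2}$. So we may drop the restriction. By \eqref{model}, the result is $|F|\cT'(w)$.
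\end{proof}

\noindent To separate the even and odd characters, put $\epsilon_+(\lambda)=\frac1{q-1}$ and $\epsilon_-(\lambda)=\mathbf 1_{\lambda=1}-\frac1{q-1}$. Then $\sum_\lambda\epsilon_\pm(\lambda)\overline\chi(\lambda)$ is the indicator function of the characters of sign $\pm$.

\begin{lemma}\label{swap}
Let $\xi$ be separated, and let $J(x,y)$ be the sum of the one-swap terms of $\epsilon_\pm(1)\phi^*(R)\cQ^\pm_R(x\xi_1,x\xi_2,y\xi_3,y\xi_4)$. For $|x|,|y|\geq q^{-1/3}$ and $|xy|\leq e^{-8/n}$,
\[
J(x,y)=\sum_{m_1,m_2\in\mathbb Z}\frac{x^{m_1}y^{m_2}}{q^{(m_1+m_2)/2}}\sum_\lambda\epsilon_\pm(\lambda)\cT_\lambda.
\]
\end{lemma}

\begin{proof}
We absorb $x,y$ into $\xi$, consider the displayed term of $\sum_{\mathrm{sym}}$, and put $z=\xi_1\xi_3$. Let $H$ be monic of degree $j$, and let $c\in\Fq^*$. Then $V_\lambda(cH)=q^{\min(m_1,m_2)}$ in the following four cases, and it is $0$ otherwise:
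\begin{align*}
&m_1=m_2>j,\ \lambda=1; &&m_1=m_2=j,\ c=1-\lambda;\\
&m_2<m_1=j,\ c=1; &&m_1<m_2=j,\ c=-\lambda.
\end{align*}
Let $\sigma_\pm=\sum_\lambda\epsilon_\pm(\lambda)$, so that $\sigma_+=1$ and $\sigma_-=0$. Summing the four cases gives
\begin{align*}
\sum_{c,\lambda}\epsilon_\pm(\lambda)&\sum_{m_1,m_2}\frac{\xi_1^{m_1}\xi_3^{m_2}V_\lambda(cH)}{q^{(m_1+m_2)/2}}\\
&=z^j\Big(\epsilon_\pm(1)\frac{qz-1}{1-z}+\sigma_\pm\Big(1+\frac1{\sqrt q\,\xi_1-1}+\frac1{\sqrt q\,\xi_3-1}\Big)\Big)\\
&=\epsilon_\pm(1)\,\frac{qz-1}{1-z}\,z^{j+1-n}\cX_\pm(\xi_1)\cX_\pm(\xi_3).
\end{align*}
Next, $c_Q(H)c_R(H)=c_{QR}(H)$, and summing by degree gives
\[
\sum_{H\in\cM}c_{QR}(H)z^{\deg H}=\frac{(qz)^{\deg QR}}{1-qz}\prod_{P\mid QR}\big(1-(qz)^{-\deg P}\big).
\]
The sum over $Q$ is therefore
\[
\sum_{(Q,R)=1}\frac{(\xi_2\xi_4)^{\deg Q}}{|Q|}\prod_{P\mid Q}\big(1-(qz)^{-\deg P}\big)=\frac{\zeta_R(\xi_2\xi_4)}{\zeta_R(\xi_2\xi_4/(qz))}.
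\]
Finally, $\frac{z}{z-1}\prod_{P\mid R}(1-(qz)^{-\deg P})=\zeta_R(1/z)$. Collecting the factors, we obtain
\[
\epsilon_\pm(1)\phi^*(R)\cX_\pm(\xi_1)\cX_\pm(\xi_3)\frac{\zeta_R(1/z)\zeta_R(\xi_2/\xi_1)\zeta_R(\xi_4/\xi_3)\zeta_R(\xi_2\xi_4)}{\zeta_R(\xi_2\xi_4/(qz))}.
\]
Since $\cX_\pm(u)\cX_\pm(1/u)=1$, this is the term $\{i,j\}=\{2,3\}$ of $J$. The other three terms follow by symmetry.
\end{proof}

\section{The Fourth Moment}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $n$ is large. Let $M_\pm(\xi)$ be the part of the moment that comes from the characters of sign $\pm$, and put
\[
D(\xi)=M_\pm(\xi)-\epsilon_\pm(1)\phi^*(R)\cQ_R^\pm(\xi).
\]
We must show that $D(\xi)\lesssim q^{3n/4}$ when all $|\xi_i|=1$. By the maximum principle on the annuli $\big|\log|\xi_i|\big|\leq i/n$, it suffices to prove this bound for separated $\xi$. For such $\xi$ write
\[
D(t\xi)=\sum_{j\in\mathbb Z}D_j(\xi)t^j,\qquad q^{-1/4}\leq|t|\leq q^{1/4}.
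\]

\step{1} We show that
\begin{equation}\label{half}
\sum_{j\leq2n}|D_j(\xi)|\lesssim q^{3n/4}.
\end{equation}
We compute the coefficients on the circle $|t|=q^{-1/4}$. There the two-swap term of $\phi^*(R)\cQ_R^\pm(t\xi)$ is $\lesssim q^n|t|^{4n}=1$. So it contributes $\lesssim q^{n/2}$ to \eqref{half}.

The coefficient of $x^{m_1}y^{m_2}$ in $M_\pm(x\xi_1,x\xi_2,y\xi_3,y\xi_4)$ is
\[
q^{-(m_1+m_2)/2}\sum_\lambda\epsilon_\pm(\lambda)\sum_{X\in\cM_{m_1},\ Y\in\cM_{m_2}}\tau_1(X)\tau_2(Y)\Pi(X,\lambda Y).
\]
The terms with $X=\lambda Y$ have $\lambda=1$. Their generating function is
\[
\epsilon_\pm(1)\phi^*(R)\sum_{(X,R)=1}\frac{\tau_1(X)\tau_2(X)}{|X|}(xy)^{\deg X},
\]
and comparing Euler products shows that this is exactly the zero-swap term.

It remains to compare the other terms with the coefficients $J_{m_1,m_2}$ of $J(x,y)$, for $m_1+m_2\leq2n$. By symmetry, suppose that $m_2\leq m_1$.

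If $m_2\geq0$ and $m_1-m_2\leq n$, then the difference is $\lesssim q^{3n/4}$, by Proposition \ref{offdiag} and Lemma \ref{swap}.

If $m_2\geq0$ and $m_1-m_2>n$, then the terms from $M_\pm$ are $\lesssim q^{3n/4}$, by Proposition \ref{offdiag}. Cauchy's estimate on $|y|=q^{-1/3}$, $|xy|=e^{-8/n}$ gives $J_{m_1,m_2}\lesssim q^{n-(m_1-m_2)/3}\leq q^{2n/3}$.

If $m_2<0$, then there are no terms from $M_\pm$. Cauchy's estimate on $|x|=1$, $|y|=q^{-1/3}$ gives $J_{m_1,m_2}\lesssim q^{(2n+m_2)/3}$.

Summing these bounds over $m_1$ and $m_2$ proves \eqref{half}.

\step{2} Let $\xi^*=(\xi_3^{-1},\xi_4^{-1},\xi_1^{-1},\xi_2^{-1})$, which is also separated. By \eqref{fe} and \eqref{mainterm}, $M_\pm$ and $\cQ_R^\pm$ satisfy the same functional equation. Hence
\[
D(t\xi)=D(t^{-1}\xi^*)\prod_{i=1}^4\cX_\pm(t\xi_i).
\]
On $|t|=1$ the product equals $t^{4n-4}\sum_{l\geq0}\beta_lt^{-l}$, where $\sum_l|\beta_l|\ll1$. Therefore
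\[
D_j(\xi)=\sum_{l\geq0}\beta_lD_{4n-4-l-j}(\xi^*).
\]
When $j>2n$, every index on the right is less than $2n$. So \eqref{half}, applied to $\xi^*$, gives $\sum_{j>2n}|D_j(\xi)|\lesssim q^{3n/4}$. Together with \eqref{half} for $\xi$, this shows that $D(\xi)\lesssim q^{3n/4}$. Adding the two signs completes the proof.
\end{proof}

\end{document}
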